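\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\QF}{\mathcal{QF}}
\newcommand{\cl}[1]{\langle #1\rangle}

\title[The components of the space of isomonodromic pairs]{The components of the space of isomonodromic pairs with opposite orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the connected components of the space of pairs of oppositely oriented $\CP$-structures with the same holonomy on a closed surface of genus $g$. There are $2^{2g}+1$ of them if $g\geq3$, and $33$ if $g=2$. Except on the quasi-Fuchsian one, the projection to the product of Teichm\"uller spaces is ramified and has infinite fibres.
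\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$, with fundamental group $\Gamma$. A marked $\CP$-structure, or projective structure, on $S$ is given by a local diffeomorphism $D:\widetilde S\to\CP$ which is equivariant under a holonomy representation $\rho:\Gamma\to\mathrm{PSL}(2,\mathbb C)$. It is considered up to isotopy and up to M\"obius transformations. We write $\cP^+$ and $\cP^-$ for the spaces of structures for which $D$ preserves, respectively reverses, the orientation, and $\cT^+$, $\cT^-$ for the corresponding Teichm\"uller spaces. This note is about the space of \textit{isomonodromic pairs}
\[
\cB=\{(\sigma,\sigma')\in\cP^+\times\cP^-\ :\ \sigma\text{ and }\sigma'\text{ have the same holonomy}\}
\]
and the map $\Psi:\cB\to\cT^+\times\cT^-$ which records the two underlying Riemann surfaces. The fibre of $\Psi$ over $(X,X')$ is the intersection $\chi_X\cap\chi_{X'}$, where $\chi_X$ is the variety of holonomies of the projective structures on $X$.

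The two invariant discs of a quasi-Fuchsian group give a point of $\cB$. These points form a connected component $\QF$, and Bers' simultaneous uniformization theorem \cite{Bers} says that $\Psi$ maps $\QF$ biholomorphically onto $\cT^+\times\cT^-$. Baba \cite{Baba23} extended part of this statement to arbitrary holonomy, by showing that $\Psi$ is a complete local branched covering. He later proved that $\chi_X\cap\chi_{X'}$ is always infinite \cite{Baba25}. These results leave two questions which, to our knowledge, have remained open. What are the components of $\cB$? And does $\Psi$ really ramify, or does Bers' theorem hold on every component? We answer both.

Call a structure $\sigma\in\cP^+$ \textit{real} if its holonomy preserves a round circle, which we take to be $\RP$. Its \textit{real curve} is $D^{-1}(\RP)/\Gamma$. If $\overline\sigma$ is the structure with developing map $\overline D$, then $(\sigma,\overline\sigma)$ belongs to $\cB$, and we call it a \textit{real pair}. It lies in $\QF$ exactly when the real curve is empty.

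\begin{theorem}\label{t:components}
The space $\cB$ has $2^{2g}+1$ connected components if $g\geq3$, and $33$ if $g=2$. Each of them contains a real pair. Two real pairs with non-empty real curves lie in the same component if and only if
\begin{itemize}
\item for $g\geq3$, their real curves have the same class in $H_1(S,\mathbb Z/2)$;
\item for $g=2$, their real curves pass through the same Weierstrass points.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t:ramification}
On every component of $\cB$ other than $\QF$, the map $\Psi$ has critical points and all its fibres are infinite. In particular, there are $X\in\cT^+$ and $X'\in\cT^-$ such that $\chi_X$ and $\chi_{X'}$ are not transverse.
\end{theorem}

By contrast, $\chi_X$ and $\chi_{\overline X}$ are transverse at real pairs, a fact that goes back to Faltings \cite{Faltings}. For every $X$ and every multi-curve $\nu$ there is exactly one real structure on $X$ with real curve $\nu$, and $\Psi$ has a holomorphic local inverse $s_\nu$ near $(X,\overline X)$ through the corresponding real pair (see \S\ref{ss:real}). These structures are the real opers of the analytic Langlands correspondence \cite{EFK,GW}.

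\begin{cor}\label{c:continuation}
Let $g\geq3$, and let $\nu,\nu'$ be non-empty multi-curves. The germ $s_{\nu'}$ is an analytic continuation of $s_\nu$ along a loop in $\cT^+\times\cT^-$ if and only if $\nu$ and $\nu'$ are homologous modulo $2$.
\end{cor}

The eigenvalues of a given parity of the quartic oscillator behave in the same way, as was found by Bender and Wu \cite{BW} and proved by Eremenko and Gabrielov \cite{EG}.

The proofs rest on an idea of Calsamiglia, Deroin and Francaviglia \cite{CDF}. A curve crossing the grafting annuli of a structure with Fuchsian holonomy becomes graftable if it is made to turn left, or right, in these annuli, and grafting along it resolves the crossings in the chosen direction. The resolution is an operation of Luo \cite{Luo}, which Ito \cite{Ito} had related to grafting. We choose the turning curve so that it can be grafted by any angle. A grafting annulus can then be passed continuously from one member of a pair to the other, and comparing the two turning directions connects different real pairs. Our choice of curve is close to Baba's construction of graftable loops transverse to a foliation by circles \cite{Baba15}. Baba's work \cite{Baba23} also covers pairs with equal orientations. We do not classify their components, but we settle the question of ramification for them in Remark~\ref{r:same}.

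\section{Isomonodromic pairs}

In this section we reduce the classification to a problem on multi-curves, and we define the invariants that appear in Theorem~\ref{t:components}.

\subsection{The map $\Psi$}
The holonomy of a projective structure on $S$ is non-elementary. By a theorem of Hejhal, Earle and Hubbard, the holonomy map from $\cP^\pm$ to the manifold of conjugacy classes of non-elementary representations is a local biholomorphism (see \cite{Dumas}). Hence $\cB$ is a complex manifold of dimension $6g-6$, the map $\Psi$ is holomorphic, and the kernel of $d\Psi$ at a pair with holonomy $\rho$ is $T_\rho\chi_X\cap T_\rho\chi_{X'}$. The subset $\QF$ is open. It is also closed, being the image of a continuous section of $\Psi$. So it is a component.

\begin{theorem}[Baba {\cite[Theorem A]{Baba23}}]\label{t:baba}
Every point of $\cB$ has a neighbourhood on which $\Psi$ is a finite branched covering of an open set. Every path in $\cT^+\times\cT^-$ has a lift starting at any given preimage of its initial point. In particular, $\Psi$ maps each component of $\cB$ onto $\cT^+\times\cT^-$.
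\end{theorem}

\subsection{Grafting}\label{ss:grafting}
A \textit{multi-curve} is a possibly empty family of finitely many disjoint essential simple closed curves, up to isotopy. Parallel components are allowed, and disjoint unions are written additively. On a hyperbolic surface $Y\in\cT^+$ we represent a multi-curve $\nu$ by geodesics with multiplicities.

For $t\geq0$, the structure $\Gr_{t\nu}(Y)\in\cP^+$ is obtained by inserting a lune of angle $td$ along each lift of each geodesic of multiplicity $d$, see \cite{Dumas}. It depends continuously on $(t,Y)$. Its holonomy $\rho_{t\nu}$ is the bending of the Fuchsian holonomy $\rho_Y$ by the angle $t$ along $\nu$. Bending is $2\pi$-periodic in $t$, and complex conjugation reverses its direction. Thus, up to conjugacy,
\begin{equation}\label{e:bending}
\overline{\rho_{(2\pi-t)\nu}}=\rho_{t\nu}.
\end{equation}
The structure $\sigma_\nu(Y):=\Gr_{2\pi\nu}(Y)$ has holonomy $\rho_Y$ and real curve $2\nu$. We will use two known theorems.
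\begin{itemize}
\item (Goldman \cite{Goldman}.) Every structure in $\cP^+$ with holonomy $\rho_Y$ is of the form $\sigma_\nu(Y)$. It is therefore determined by the isotopy class of its real curve.
\item (Scannell and Wolf \cite{SW}.) For fixed $t$ and $\nu$, the map sending $Y$ to the Riemann surface underlying $\Gr_{t\nu}(Y)$ is a diffeomorphism of $\cT^+$.
\end{itemize}

Given multi-curves $\lambda$ and $\mu$, the pairs $(\sigma_\lambda(Y),\overline{\sigma_\mu(Y)})$ with $Y\in\cT^+$ form a connected subset of $\cB$. We denote by $[\lambda,\mu]$ the component which contains it. Note that $[\lambda,\mu]=\QF$ if and only if $\lambda=\mu=\emptyset$, since the developing maps of a pair in $\QF$ are injective.

\subsection{Real pairs}\label{ss:real}
The next two lemmas are not new, but their proofs are short. The first is due to Faltings \cite{Faltings} and Goldman \cite{Goldman}. For the second, see the discussion of opers and anti-opers in \cite{EFK,GW}.

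\begin{lemma}\label{l:real}
The real structures are exactly the structures $\Gr_{\pi\nu}(Y)$. The real curve of $\Gr_{\pi\nu}(Y)$ is $\nu$.
\end{lemma}

\begin{proof}
A half-turn with two fixed points in $\RP$ preserves $\RP$. So $\Gr_{\pi\nu}(Y)$ is real, and each lune of angle $\pi$ contains one real arc.

Conversely, let $\sigma$ be real, with real curve $\nu$. The metric $|dz|/|\mathrm{Im}\,z|$ pulls back to a hyperbolic metric on $S\setminus\nu$, which is complete because $S$ is compact. Hence each component of the preimage of $S\setminus\nu$ in $\widetilde S$ develops bijectively onto a half-plane. A null-homotopic component of $\nu$ would develop onto the whole of $\RP$, so it would bound a disc on both sides, and $S$ would be a sphere. Thus $\nu$ is a multi-curve. The ends of $S\setminus\nu$ have finite modulus, so they are funnels. A lift of a component of $\nu$ develops onto an interval, and together with the two adjacent lifted funnels it fills the round disc with this interval as a diameter. This disc is a lune of angle $\pi$. Removing these lunes and identifying their two sides by the half-turn gives a hyperbolic surface $Y$ with $\sigma=\Gr_{\pi\nu}(Y)$.
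\end{proof}

\begin{lemma}\label{l:fibre}
Every point of $\Psi^{-1}(X,\overline X)$ is a real pair.
\end{lemma}

\begin{proof}
Write the point as $(\sigma_1,\overline{\sigma_2})$, where $\sigma_1,\sigma_2$ are structures on $X=\Gamma\backslash\mathbb H^2$ with developing maps $D_1,D_2$ and holonomies $\rho,\overline\rho$. Lift $D_j$ to a holomorphic map $u_j:\mathbb H^2\to\mathbb C^2$ with $\det(u_j,u_j')=1$. Then $u_j''+q_ju_j=0$, where $2q_j$ is the Schwarzian derivative of $D_j$, and $q=q_2-q_1$ is a holomorphic quadratic differential on $X$. Put
\[
\phi=\det(u_1,\overline{u_2}),\qquad W=\overline\phi\,\partial_z\phi-\phi\,\partial_z\overline\phi .
\]
We have $\partial_z^2\phi=-q_1\phi$ and $\partial_z^2\overline\phi=-q_2\overline\phi$, so $\partial_zW=q|\phi|^2$. For $\gamma\in\Gamma$, equivariance gives $\phi\circ\gamma=\pm|\gamma'|\phi$, and therefore $W\circ\gamma=\overline{\gamma'}\,W$. Hence the form $\overline q\,W\,d\overline z$ descends to $X$. Its differential is $|q|^2|\phi|^2\,dz\wedge d\overline z$, so $q\phi=0$ by Stokes' theorem. The zero set $\{D_1=\overline{D_2}\}$ of $\phi$ has empty interior. Thus $q=0$ and $\sigma_1=\sigma_2$.

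It follows that $\rho$ is conjugate to $\overline\rho$, that is, $\rho$ commutes with an anti-M\"obius map $J$. As $\rho$ is non-elementary, $J^2$ is the identity. Moreover $J$ is not conjugate to the antipodal map, whose centralizer is compact. So $J$ is the reflection in a circle, and $\rho$ preserves this circle.
\end{proof}

By these lemmas and the theorem of Scannell and Wolf, the real curve gives a bijection from $\Psi^{-1}(X,\overline X)$ to the set of multi-curves. The same theorem shows that, at a real pair, the image of $d\Psi$ contains the tangent space to $\{(X,\overline X):X\in\cT^+\}$. This subspace is totally real of half dimension, so the complex linear map $d\Psi$ is invertible. This defines the germs $s_\nu$ of the introduction.

\begin{prop}\label{p:reduction}
Every component of $\cB$ contains a real pair. A real pair with real curve $\nu$ lies in $[\nu,\emptyset]$.
\end{prop}

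\begin{proof}
The first assertion follows from Theorem~\ref{t:baba} and Lemma~\ref{l:fibre}. For the second, by \eqref{e:bending} the pairs $(\Gr_{t\nu}(Y),\overline{\Gr_{(2\pi-t)\nu}(Y)})$ with $\pi\leq t\leq2\pi$ form a path in $\cB$. It joins the real pair to $(\sigma_\nu(Y),\overline{\sigma_\emptyset(Y)})$.
\end{proof}

\subsection{Invariants}
In genus two the marking labels the six Weierstrass points, so we can compare them on different Riemann surfaces.

\begin{prop}\label{p:invariants}
If two real pairs lie in the same component of $\cB$, their real curves are homologous modulo $2$. If $g=2$, they also pass through the same Weierstrass points. Every class in $H_1(S,\mathbb Z/2)$, and for $g=2$ each of the $32$ sets of Weierstrass points of even cardinality, is realized by a non-empty real curve.
\end{prop}

\begin{proof}
We use the classical relation between projective structures and lifts of their holonomy. The map $(u,v)\mapsto(u/v,\,v^{-2}\partial_z)$ identifies $(\mathbb C^2\setminus0)/\pm1$ with the space of non-zero tangent vectors of $\CP$. It commutes with $\mathrm{SL}(2,\mathbb C)$ and with complex conjugation. Fix a smooth simple closed curve $c$. Given a projective structure, the velocity of the development of $c$ is a path from a vector $\xi$ to $\rho(c)\xi$. Lift this path to $\mathbb C^2\setminus0$. Exactly one of the two lifts of $\rho(c)$ to $\mathrm{SL}(2,\mathbb C)$ sends its initial point to its final point. Whether the two members of a pair select the same lift is a locally constant condition on $\cB$.

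For a real pair the two selected lifts are complex conjugate. They are equal exactly when $\rho(c)$ preserves each half-plane, that is, when $c$ crosses the real curve an even number of times. This proves the first assertion.

Let $g=2$, and let $\widehat\Gamma\supset\Gamma$ be the fundamental group of the quotient orbifold of $S$ by the hyperelliptic involution. This involution preserves every complex structure and every holomorphic quadratic differential, hence every projective structure. So $D$ is equivariant under an extension $\widehat\rho$ of $\rho$ to $\widehat\Gamma$. The extension depends only on $\rho$, which has trivial centralizer. A Weierstrass point corresponds to a conjugacy class of involutions $s\in\widehat\Gamma$, and $D$ sends the fixed point of $s$ to one of the two fixed points of $\widehat\rho(s)$. Whether the two members of a pair select the same fixed point is again a locally constant condition. For a real pair it holds exactly when the Weierstrass point lies on the real curve.

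Every class modulo $2$ is represented by an essential simple closed curve. If $g=2$, a Weierstrass point of $\Gr_{\pi\nu}(Y)$ lies on the real curve exactly when the corresponding point of $Y$ lies on a geodesic of $\nu$ of odd multiplicity. To realize a non-empty even set, join its points in pairs by disjoint arcs in the quotient sphere and take their preimage. To realize the empty set, take a separating curve.
\end{proof}

\section{Transfer of grafting annuli}

\subsection{The operations $L$ and $R$ on multi-curves}\label{ss:LR}
Put two multi-curves $\alpha$ and $\lambda$ in minimal position. Let $L_\alpha\lambda$ be obtained from $\alpha\cup\lambda$ by resolving every crossing so that a path arriving along $\lambda$ turns left onto $\alpha$. Define $R_\alpha\lambda$ by turning right. These are Luo's operations \cite{Luo}. Reversing the path at each crossing shows that
\begin{equation}\label{e:swap}
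L_\alpha\lambda=R_\lambda\alpha .
\end{equation}
Also $L_\alpha\emptyset=R_\alpha\emptyset=\alpha$, and both operations add homology classes modulo $2$.

Let $\beta$ be a single curve, and let $k=i(\lambda,\beta)$ be the geometric intersection number. If $k=0$, then $L_\beta\lambda=R_\beta\lambda=\lambda+\beta$. If $k>0$, then $L_\beta\lambda$ is obtained by cutting the $k$ strands of $\lambda$ along $\beta$ and reconnecting them with a shift of one step to the left, and $R_\beta$ shifts them one step to the right. Writing $T_\beta$ for the left Dehn twist, we get
\begin{equation}\label{e:twist}
R_\beta L_\beta\lambda=\lambda\ \text{ if }k>0,\qquad\qquad T_\beta\lambda=L_\beta^{k}\lambda\ \text{ for all }k\geq0.
\end{equation}
Such shifts do not change the arcs into which $\alpha$ cuts $\lambda$, so they preserve minimal position with $\alpha$. Hence $L_\alpha$ is the composition, in any order, of the operations $L_\beta$ over the components $\beta$ of $\alpha$. The same holds for $R_\alpha$.

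\subsection{Radial curves}\label{ss:radial}
Let $\beta$ be an oriented simple closed geodesic of length $\ell$ on $Y$. Normalize $\rho_Y$ so that $\beta$ acts by $z\mapsto e^\ell z$, and write $z=e^{x+i\theta}$. Then $\widetilde Y=\{0<\theta<\pi\}$, and the axis of $\beta$ is $\widetilde\beta=\{\theta=\pi/2\}$.

Let $\sigma\in\cP^+$ have holonomy $\rho_Y$. We say that a piecewise smooth simple closed curve $b$ isotopic to $\beta$ is \textit{radial} in $\sigma$ if its $\beta$-invariant lift develops as
\[
x\longmapsto e^{x+i\Theta(x)},\qquad x\in\mathbb R,
\]
for a continuous function $\Theta$. Then $\Theta(x+\ell)=\Theta(x)+2\pi k$ for some integer $k$. For $t\geq0$ consider the annulus
\[
E_t=\{x+i\theta\ :\ \Theta(x)\leq\theta\leq\Theta(x)+t\}\,/\,(\ell+2\pi ik)\mathbb Z ,
\]
with the projective structure given by the exponential. Cut $\sigma$ along $b$. Glue the right side of $b$ to the lower boundary of $E_t$ by the developing map, and the left side to the upper boundary by the developing map followed by $z\mapsto e^{it}z$. Mark the new surface by collapsing the vertical segments of $E_t$.

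We obtain a continuous path of structures $\Gr_t(\sigma,b)\in\cP^+$ starting at $\sigma$. The left side of each lift of $b$ has been rotated by the angle $t$ about the fixed points of its holonomy. Hence the holonomy of $\Gr_t(\sigma,b)$ is the bending $\rho_{t\beta}$ of $\rho_Y$. \emph{It does not depend on $\sigma$ or on $b$.}

\subsection{Construction of radial curves}
Fix $Y_0\in\cT^+$. Let $Y_K$ be obtained from it by the Fenchel--Nielsen twist along $\beta$ which translates the left side of $\widetilde\beta$ by $-K$ in the coordinate $x$.

\begin{lemma}\label{l:construction}
Let $\lambda$ be a multi-curve with $k=i(\lambda,\beta)>0$. For all large $K$, the structure $\sigma_\lambda(Y_K)$ contains a radial curve isotopic to $\beta$ for which $\Theta$ is strictly increasing and $\Theta(x+\ell)=\Theta(x)+2\pi k$.
\end{lemma}

\begin{proof}
We first describe the position of $\lambda$. Let $\Lambda_j$, $j\in\mathbb Z$, be the lifts of its geodesics which cross $\widetilde\beta$, numbered so that the abscissae $x_j$ of the crossings increase. Let $d_j$ be the multiplicity of $\Lambda_j$, and let $e^{a_j}$ and $-e^{a_j'}$ be its endpoints. On each side of $\widetilde\beta$, the geodesic $\Lambda_j$ goes on to cross a next lift of $\beta$, and its endpoint lies in the closed interval cut off by that lift. These two intervals avoid $0$ and $\infty$. As $K$ varies, the one on the right stays fixed and the one on the left is multiplied by $e^{-K}$. So $a_j-a_j'\to+\infty$ as $K\to+\infty$, uniformly in $j$ by periodicity. Consequently, for large $K$, each $\Lambda_j$ is the graph $\theta=h_j(x)$ of a decreasing function on $(a_j',a_j)$, and all the angles between $\lambda$ and $\beta$ are as small as we wish.

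Now we build the curve. As in \cite{CDF}, we enter and leave each lune at points slightly displaced from the crossing. For small $\varepsilon>0$, let $p_j^\pm$ be the point of $\Lambda_j$ with abscissa $x_j\pm\varepsilon$. The lune inserted along $\Lambda_j$ consists of $d_j$ copies of the sphere slit along $\overline{\Lambda_j}$. Each circle $\{x=\text{const}\}$ with $|x-x_j|\leq\varepsilon$ meets the slit exactly once. So the lune contains the quadrilateral
\[
|x-x_j|\leq\varepsilon,\qquad h_j(x)\leq\theta\leq h_j(x)+2\pi d_j ,
\]
developed by the exponential. Since $h_j$ decreases, its lower side is attached to the side of $\Lambda_j$ from which $\widetilde\beta$ arrives. We cross the lune from $p_j^-$ to $p_j^+$ along the arc
\[
\theta=h_j(x)+\pi d_j\,\frac{x-x_j+\varepsilon}{\varepsilon},
\]
on which $\theta$ is strictly increasing if $\varepsilon$ is small. Then we follow the geodesic segment from $p_j^+$ to $p_{j+1}^-$. It goes from $\{\theta<\pi/2\}$ to $\{\theta>\pi/2\}$, and both $x$ and $\theta$ increase strictly along it. The resulting path is $\beta$-invariant and develops as required, since the $d_j$ add up to $k$ over a period.

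It remains to check that its projection to $S$ is simple. The geodesic segments project to small perturbations of the arcs of $\beta\setminus\lambda$, which are disjoint in the surface cut along $\lambda$. Next consider the lune of a lift $\Lambda$ of a geodesic of $\lambda$. It contains one arc for each lift $\beta'$ of $\beta$ crossing $\Lambda$. As $\varepsilon\to0$, the development of this arc tends to the round circle containing the geodesic perpendicular to $\beta'$ at $\beta'\cap\Lambda$. By the collar lemma, the distances between the points $\beta'\cap\Lambda$ have a positive lower bound depending only on $\ell$. For large $K$ the perpendiculars are almost orthogonal to $\Lambda$, so they are pairwise ultraparallel and the circles are disjoint. The circles fall into finitely many orbits under the stabilizer of $\Lambda$. Hence the arcs are pairwise disjoint for small $\varepsilon$.
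\end{proof}

\subsection{Computation of the real curve}

\begin{lemma}\label{l:computation}
Let $\lambda$ be any multi-curve. For all large $K$, the structure $\sigma_\lambda(Y_K)$ contains a radial curve $b$ isotopic to $\beta$ such that
\[
\Gr_{2\pi}(\sigma_\lambda(Y_K),b)=\sigma_{L_\beta\lambda}(Y_K).
\]
The same holds with $Y_{-K}$ and $R_\beta$ in place of $Y_K$ and $L_\beta$.
\end{lemma}

\begin{proof}
If $i(\lambda,\beta)=0$, take for $b$ the geodesic $\beta$, or one of its two copies if $\beta$ is a component of $\lambda$. Otherwise take the curve of Lemma~\ref{l:construction}. Define $\xi_n$ by $\Theta(\xi_n)=n\pi$. The sequence $\xi_n$ increases, and $\xi_{n+2k}=\xi_n+\ell$. So $b$ crosses the real curve $2\lambda$ at exactly $2k$ points, and the two are in minimal position. In $E_{2\pi}$ the real curve consists of the horizontal segments $\theta=n\pi$. Such a segment joins the point of abscissa $\xi_n$ on the lower boundary to the point of abscissa $\xi_{n-2}$ on the upper boundary. The strands are thus reconnected with a shift of two steps to the left, and the new real curve is $L_\beta^2(2\lambda)=2L_\beta\lambda$. We conclude by Goldman's theorem. The second assertion is the mirror image of the first.
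\end{proof}

\begin{prop}\label{p:transfer}
For all multi-curves $\alpha,\lambda,\mu$ we have
\[
[L_\alpha\lambda,\mu]=[\lambda,L_\alpha\mu]\qquad\text{and}\qquad[R_\alpha\lambda,\mu]=[\lambda,R_\alpha\mu].
\]
\end{prop}

\begin{proof}
By \S\ref{ss:LR} we may assume that $\alpha$ is a single curve $\beta$. Take $Y=Y_K$ with $K$ so large that Lemma~\ref{l:computation} provides radial curves $b$ in $\sigma_\lambda(Y)$ and $b'$ in $\sigma_\mu(Y)$. By \S\ref{ss:radial} and \eqref{e:bending}, the pairs
\[
\Big(\Gr_t(\sigma_\lambda(Y),b),\ \overline{\Gr_{2\pi-t}(\sigma_\mu(Y),b')}\Big),\qquad 0\leq t\leq2\pi,
\]
form a path in $\cB$. It starts in $[\lambda,L_\beta\mu]$ and ends in $[L_\beta\lambda,\mu]$. For $R_\beta$ we use $Y_{-K}$.
\end{proof}

\begin{rem}
Suppose that $\lambda$ and $\beta$ are two curves meeting once. Then the proposition gives $[T_\beta\lambda,\emptyset]=[\lambda,\beta]=[T_\beta^{-1}\lambda,\emptyset]$. So the two turning directions already produce two points of $\Psi^{-1}(X,\overline X)$ in one component.
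\end{rem}

\section{Connectedness}

We now deduce the results of the introduction from Proposition~\ref{p:transfer}. The first step is to see that components do not remember the turning direction.

\begin{lemma}\label{l:direction}
For all multi-curves $\alpha,\lambda,\mu$ we have $[L_\alpha\lambda,\mu]=[R_\alpha\lambda,\mu]$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{p:transfer} and \eqref{e:swap} alternately. First, the bracket is symmetric:
\[
[\lambda,\mu]=[L_\mu\lambda,\emptyset]=[R_\lambda\mu,\emptyset]=[\mu,\lambda].
\]
The lemma then follows from
\[
[L_\alpha\lambda,\mu]=[\lambda,L_\alpha\mu]=[\lambda,R_\mu\alpha]=[R_\mu\lambda,\alpha]=[L_\lambda\mu,\alpha]=[\mu,L_\lambda\alpha]=[\mu,R_\alpha\lambda].\qedhere
\]
\end{proof}

Declare two non-empty multi-curves $\lambda,\lambda'$ equivalent if $[\lambda,\mu]=[\lambda',\mu]$ for every multi-curve $\mu$, including the empty one. Let $\cl\lambda$ be the class of $\lambda$, and let $G$ be the set of classes. By Proposition~\ref{p:transfer} and Lemma~\ref{l:direction}, the operations $L_\alpha$ and $R_\alpha$ induce one and the same map $A_\alpha:G\to G$. It is the composition, in any order, of the maps $A_\beta$ over the components $\beta$ of $\alpha$. For non-empty $\alpha$ and $\lambda$, equation \eqref{e:swap} gives
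\begin{equation}\label{e:commute}
A_\alpha\cl\lambda=A_\lambda\cl\alpha .
\end{equation}
In particular $A_\alpha$ depends only on $\cl\alpha$. A mapping class $\varphi$ acts on $\cB$ and sends $[\lambda,\mu]$ to $[\varphi\lambda,\varphi\mu]$. So it acts on $G$, and $\varphi A_\alpha\varphi^{-1}=A_{\varphi\alpha}$.

\begin{lemma}\label{l:relations}
Let $\beta$ and $\gamma$ be simple closed curves.
\begin{enumerate}
\item The map $A_\beta^2$ is the identity of $G$.
\item If $i(\beta,\gamma)=1$, then $A_\beta A_\gamma=A_\gamma A_\beta=A_{T_\beta\gamma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\lambda$ crosses $\beta$, then $A_\beta^2\cl\lambda=\cl{R_\beta L_\beta\lambda}=\cl\lambda$ by \eqref{e:twist}. The second formula of \eqref{e:twist} then shows that the square of any Dehn twist acts trivially on $G$. If $\lambda$ is disjoint from $\beta$, choose a curve $\delta$ crossing both. Then $T_\delta^2\lambda$ is equivalent to $\lambda$, and it crosses $\beta$ by \cite[Proposition 3.4]{FM}. We are back in the first case.

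(2) Let $(x,y,z)$ be any ordering of the three curves $\beta,\gamma,T_\beta\gamma$. We claim that
\begin{equation}\label{e:triangle}
A_xA_y\cl\lambda=A_z\cl\lambda
\end{equation}
for all non-empty $\lambda$. The three curves pairwise meet once, and $z=T_x^{\pm1}y$. So $\cl{T_xy}=\cl z$, and $T_xA_y=A_zT_x$. By \eqref{e:twist} and part (1), $T_x\cl\kappa$ equals $\cl\kappa$ if $i(\kappa,x)$ is even and $A_x\cl\kappa$ if it is odd. The numbers $i(\lambda,x)$ and $i(L_y\lambda,x)$ have opposite parities. Evaluating $T_xA_y=A_zT_x$ at $\cl\lambda$ therefore gives
\begin{align*}
A_xA_y\cl\lambda&=A_z\cl\lambda&&\text{if $i(\lambda,x)$ is even,}\\
A_zA_x\cl\lambda&=A_y\cl\lambda&&\text{if $i(\lambda,x)$ is odd.}
\end{align*}
Since the ordering is arbitrary, \eqref{e:triangle} holds when $i(\lambda,x)$ is even and when $i(\lambda,y)$ is odd. Applying $A_x$ shows that \eqref{e:triangle} is equivalent to the same identity with $y$ and $z$ exchanged. So it also holds when $i(\lambda,z)$ is odd. One of these three cases occurs, because the sum of the three intersection numbers is even.
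\end{proof}

\begin{prop}\label{p:classes}
The set $G$ has at most $2^{2g+1}$ elements. If $g\geq3$, two non-empty multi-curves which are homologous modulo $2$ are equivalent.
\end{prop}

\begin{proof}
Let $c_0,\ldots,c_{2g}$ be the Humphries curves, whose Dehn twists generate the mapping class group (see \cite[\S4.4]{FM}). Here $c_1,\ldots,c_{2g}$ is a chain, $c_0$ meets $c_4$ once and misses the others, and $c_0,c_1,c_3$ bound a pair of pants with connected complement. By Lemma~\ref{l:relations}, the $A_{c_j}$ commute and have trivial squares. Let $V$ be the $\mathbb Z/2$-vector space with basis $v_0,\ldots,v_{2g}$. We get homomorphisms
\[
a:V\to\mathrm{Sym}(G),\quad a(v_j)=A_{c_j},\qquad\quad h:V\to H_1(S,\mathbb Z/2),\quad h(v_j)=[c_j].
\]
The kernel of $h$ is $\{0,w\}$, where $w=v_0+v_1+v_3$. Put $e=\cl{2c_1}$. By \eqref{e:commute}, every non-empty $\lambda$ satisfies
\begin{equation}\label{e:unit}
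A_\lambda e=A_{c_1}^2\cl\lambda=\cl\lambda .
\end{equation}

Consider the linear maps $t_j(v)=v+(h(v)\cdot[c_j])\,v_j$. They fix $w$, and checking on the basis with Lemma~\ref{l:relations} gives
\[
T_{c_j}\,a(v)\,T_{c_j}^{-1}=a(t_jv),\qquad T_{c_j}h(v)=h(t_jv).
\]
The mapping class group acts transitively on non-separating curves, and on pairs of pants with connected complement. Writing mapping classes as words in the $T_{c_j}$, we deduce two facts.
\begin{enumerate}
\item[(i)] If $\beta$ is non-separating, then $A_\beta=a(v)$ for some $v$ with $h(v)=[\beta]$.
\item[(ii)] If $\beta,\beta',\beta''$ bound a pair of pants with connected complement, then $A_\beta A_{\beta'}A_{\beta''}=a(w)$.
\end{enumerate}

Fact (i) also holds for a separating curve $\beta$. Indeed, choose a non-separating curve $x$ with $i(x,\beta)=2$. Then $y=L_\beta x$ is a single curve, homologous to $x$ modulo $2$. By \eqref{e:commute} we have $\cl y=A_x\cl\beta$, so $\cl\beta=A_xA_ye$. By (i) for $x$ and $y$, this class is either $e=\cl{2c_1}$ or $a(w)e=\cl{c_0+c_1+c_3}$. Since $A_\beta$ depends only on $\cl\beta$, it equals $a(0)$ or $a(w)$.

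Applying this to the components of a non-empty multi-curve $\lambda$ and using \eqref{e:unit}, we find that $\cl\lambda=a(v)e$ for some $v$ with $h(v)=[\lambda]$. This gives the first assertion, and reduces the second to the equality $a(w)e=e$.

If $g\geq3$, the surface contains a four-holed sphere with connected complement. Let $\delta_1,\ldots,\delta_4$ be its boundary curves. Choose in it two curves $x_{12}$ and $x_{23}$ meeting twice, where $x_{ij}$ bounds a pair of pants with $\delta_i$ and $\delta_j$. The curve $x_{13}=L_{x_{12}}x_{23}$ is the image of $x_{23}$ by a half-twist, and it bounds a pair of pants with $\delta_1$ and $\delta_3$. These three pairs of pants have connected complements. So $A_{x_{ij}}=A_{\delta_i}A_{\delta_j}a(w)$ by (ii), and all these maps lie in the abelian group $a(V)$. The relation $\cl{x_{13}}=A_{x_{12}}\cl{x_{23}}$ now reads
\[
A_{\delta_1}A_{\delta_3}\,a(w)\,e=A_{\delta_1}A_{\delta_3}\,e .
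\]
Hence $a(w)e=e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:components}]
By Proposition~\ref{p:reduction}, the components other than $\QF$ are the $[\nu,\emptyset]$ with $\nu\neq\emptyset$, and $[\nu,\emptyset]$ contains all real pairs with real curve $\nu$. This component depends only on $\cl\nu$. If $g\geq3$, Propositions~\ref{p:invariants} and~\ref{p:classes} show that these components are in bijection with $H_1(S,\mathbb Z/2)$. If $g=2$, there are at most $32$ of them by Proposition~\ref{p:classes}. The set of Weierstrass points on the real curve takes $32$ values on them by Proposition~\ref{p:invariants}. So there are exactly $32$, and this invariant separates them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ramification}]
Let $\mathcal C=[\nu,\emptyset]$ with $\nu\neq\emptyset$, and let $\beta$ cross $\nu$. The multi-curves $T_\beta^{2n}\nu$ are distinct and equivalent. So the fibre of $\Psi|_{\mathcal C}$ over $(X,\overline X)$ is infinite. If $\Psi|_{\mathcal C}$ had no critical point, it would be a covering map by Theorem~\ref{t:baba}. It would then be injective, since $\cT^+\times\cT^-$ is simply connected. This is a contradiction.

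Suppose now that the fibre of $\Psi|_{\mathcal C}$ over some point $p$ is finite, and let $N$ be the sum of the local degrees at its points. Since $\Psi$ is open, the set $U$ of points with more than $N$ preimages in $\mathcal C$ is open, and we have seen that it is not empty. Identify $\cT^+\times\cT^-$ smoothly with $\mathbb R^{12g-12}$. The critical set of $\Psi|_{\mathcal C}$ is a proper analytic subset, hence a countable union of submanifolds of real codimension at least two. So for almost every $p'\in U$ the segment $[p',p)$ contains no critical value. Lift $[p',p]$ starting from $N+1$ distinct points of $\mathcal C$. The lifts remain distinct over $[p',p)$, and they end in the fibre over $p$. This contradicts the definition of $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:continuation}]
The germ $s_\nu$ continues to $s_{\nu'}$ exactly when the two real pairs are joined by a path in $\cB$ avoiding the critical set of $\Psi$. A proper analytic subset does not disconnect a component, so the statement follows from Theorem~\ref{t:components}.
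\end{proof}

\begin{rem}\label{r:same}
Baba's theorem also holds for pairs of distinct structures in $\cP^+$ with the same holonomy, with target $(\cT^+\times\cT^+)\setminus\Delta$, where $\Delta$ is the diagonal. In that case every component is ramified. Indeed, $\Delta$ has complex codimension $3g-3\geq3$, so the target is simply connected, and an unramified component would be the image of a holomorphic section. By Hartogs' theorem this section would extend across $\Delta$. Over $\Delta$ its two members would coincide, since a structure on a given Riemann surface is determined by its holonomy (see \cite{Dumas}). As the holonomy map is locally injective, they would also coincide near $\Delta$, which is absurd.
\end{rem}

\end{document}
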